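\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\s}{\sigma}
\newcommand{\al}{\alpha}
\newcommand{\g}{\gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\w}{\omega}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}

\title[$C^{\s+\al}$ estimates for general L\'evy operators]{$C^{\s+\al}$ estimates for concave parabolic equations driven by general L\'evy operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
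We prove the Evans--Krylov and Schauder estimates for parabolic Bellman equations of any order $\s\in(0,2]$ when ellipticity is imposed only on the Fourier symbols. This condition is necessary. The L\'evy measures may be singular, atomic or one-sided, critical drifts are allowed, and the estimates are uniform as $\s\to1$ and $\s\to2$. For $\s<1$ we find the optimal range of exponents, up to the endpoint. The proof does not use the Krylov--Safonov estimate. In fact we show that this estimate is false in the same class, which answers a question of Fern\'andez-Real and Ros-Oton.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the interior regularity of solutions to the Bellman equation
\begin{align}\label{eq}
u_t-\inf_{a\in\mathcal A}(L_au+f_a)=0\quad\text{in }Q_1,\qquad Q_r:=B_r\times(-r,0].
\end{align}
Each $L_a$ is a L\'evy operator, that is, an operator of the form
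\begin{align*}
L\phi(x)&=\tr(AD^2\phi(x))+\mathbf b\cdot D\phi(x)+\int\delta\phi(x;y)\,\mu(dy),\\
\delta\phi(x;y)&=\phi(x+y)-\phi(x)-D\phi(x)\cdot y\,\chi_{B_1}(y),
\end{align*}
with $A\ge0$, $\mu\ge0$ and $\int\min(1,|y|^2)\,d\mu<\infty$. Its symbol $\psi$ is defined by $Le^{ix\cdot\xi}=-\psi(\xi)e^{ix\cdot\xi}$. For $\s\in(0,2]$, $0<\lambda\le\Lambda$ and $\beta\ge0$, we write $L\in\cG^\s(\lambda,\Lambda,\beta)$ if
\begin{align}\label{class}
\re\psi(\xi)\ge\lambda|\xi|^\s-\beta,\qquad|\psi(\xi)|\le\Lambda|\xi|^\s+\beta\qquad\text{for all }\xi\in\R^n.
\end{align}

Equation \eqref{eq} is the dynamic programming equation of a controlled jump process. Singular measures occur as soon as the noise has independent components, since $\mu$ is then carried by finitely many lines. These lines may change with the control, so the measures $\mu_a$ are typically mutually singular.

For second order equations, the $C^{2,\al}$ estimate is due to L. Evans \cite{E} and N. Krylov \cite{K}. L. Caffarelli and L. Silvestre \cite{CS} proved the non-local elliptic version for smooth symmetric kernels. J. Serra \cite{S} removed the smoothness assumption, and Schauder estimates were obtained in \cite{S,JX}.

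In the parabolic case, H. Chang-Lara and G. D\'avila \cite{CD} treated smooth non-symmetric kernels with critical drift, for $\s\in[1,2)$ and data that are Lipschitz in time. Rough kernels and H\"older data were handled by H. Chang-Lara and D. Kriventsov \cite{CK} and, without symmetry, by H. Dong and H. Zhang \cite{DZ}. The latter is the closest earlier result. There are also versions for Dini data \cite{DJZ} and variable orders \cite{KL}, two directions that we do not pursue.

All these works assume that $\mu$ has a density with pointwise upper and lower bounds, and all rely on the Krylov--Safonov theory. For singular measures, Schauder estimates are known for linear equations; see X. Fern\'andez-Real and X. Ros-Oton \cite{FRRO} and Z. Hao, Z. Wang and M. Wu \cite{HWW}.

Our main result is that \eqref{class} suffices in the nonlinear case. The H\"older spaces below are parabolic and are defined in Section \ref{prelim}.

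\begin{theorem}\label{main}
There is $\bar\al\in(0,1/2]$, depending only on $n,\lambda,\Lambda$, with the following property. Let $\s\in(0,2]$ and
\[
0<\al<\al_*(\s):=\min\{\s,\max\{\bar\al,1-\s\}\}.
\]
Let the operators $L_a\in\cG^\s(\lambda,\Lambda,\beta)$ be translation invariant or, more generally, have $C^\al$ coefficients in the sense of Definition \ref{coef}. Then every viscosity solution $u\in C^\al(\R^n\times(-1,0])$ of \eqref{eq} satisfies
\begin{align}\label{est}
\|u\|_{C^{\s+\al}(Q_{1/2})}\le C\Big(\|u\|_{C^\al(\R^n\times(-1,0])}+\sup_a[f_a]_{C^\al(Q_1)}\Big).
\end{align}
The constant $C$ depends only on $n,\lambda,\Lambda,\beta,\al$ and a positive lower bound for $\al_*(\s)-\al$.
\end{theorem}

Up to the value of the small exponent, this contains the estimate of \cite{CD} (Remark \ref{recover}) and \cite[Theorem 1.1]{DZ}. It appears to be new already for the stationary equation
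\[
\sup_a\sum_{i=1}^n\big(-\partial^2_{e_{a,i}}\big)^{\s/2}u=0,
\]
where $(e_{a,i})_i$ are orthonormal bases. The global $C^\al$ norm in \eqref{est} cannot be replaced by the $L^\infty$ norm, even for kernels comparable to that of the fractional Laplacian \cite{S}. The next theorem shows that the other restrictions are also needed.

\begin{theorem}\label{sharp}
\begin{enumerate}
\item If $L$ satisfies the upper bound in \eqref{class}, and \eqref{est} holds for the equations $u_t=Lu+f$, then $L$ satisfies the lower bound in \eqref{class} for some $\lambda>0$ and $\beta$.
\item If $\s<1$, some equation \eqref{eq} with $f_a=0$ has a Lipschitz solution that is not $C^1$ in $x$. For every $\s$, the derivative $u_t$ need not be $C^1$ in $t$, even for smooth $f_a$.
\item If $\s\in[1,2)$ and $\al\in(0,2-\s)$, some equation \eqref{eq} with uniformly Lipschitz $f_a$ has a bounded Lipschitz solution equal to $-|x_1|^{\s+\al}$ in $Q_1$.
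\end{enumerate}
\end{theorem}

Thus, for $\s<1$, the range $\al<\min\{\s,1-\s\}$ is the best one valid for all $\lambda,\Lambda$, up to the endpoint. For $\s\ge1$ the exponent must depend on the ellipticity constants; for $\s=2$ and $n\ge4$ this was shown in \cite{FR}. Our $\bar\al$ comes from a compactness argument and is not explicit.

The H\"older estimate for symmetric operators of this class, with no regularity of the coefficients, is posed as an open question in \cite{FRRO}. The answer is negative, so the usual route to Theorem \ref{main} is not available.

\begin{theorem}\label{noKS}
For every $n\ge1$ and $\s\in(0,2)$ there are $\lambda,\Lambda$ such that the following holds. For every $\e>0$ there are symmetric operators $L_x\in\cG^\s(\lambda,\Lambda,0)$ and a smooth function $u$ with
\[
|u|\le4\text{ in }\R^n,\qquad L_xu(x)=0\text{ in }B_1,\qquad\operatorname{osc}_{B_\e}u\ge1.
\]
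\end{theorem}

As in \cite{S,DZ}, we reduce Theorem \ref{main} to a Liouville theorem. It concerns the functions $v_a=L_au-u_t+f_a\ge0$, with $f_a$ constant. As in \cite{CS}, concavity makes $\nu*u-u$ a subsolution for every probability density $\nu$. We keep the term that is usually discarded: wherever $v_a$ vanishes,
\[
(L_a-\partial_t)(\nu*u-u)=\nu*v_a.
\]
So at a maximum point of $\nu*u-u$ some $v_a$ is small on average, and $u$ nearly solves a linear equation. Using this at many scales at once, we bound the values of each $v_b$ by its averages (Lemma \ref{hartogs}), in the spirit of Hartogs' lemma for subharmonic functions. Together with a barrier and the Lebesgue differentiation theorem, this replaces the weak Harnack inequality.

Section \ref{prelim} contains the definitions and the linear estimates. In Section \ref{eqLu} we derive the equations for $v_a$ and the bound by averages. The Liouville theorem is proved in Section \ref{liouv}, and Theorem \ref{main} in Section \ref{reg}. Section \ref{examples} contains the proofs of Theorems \ref{sharp} and \ref{noKS}.

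\section{Preliminaries and viscosity solutions}\label{prelim}

For $X=(x,t)$ let $|X|=\max(|x|,|t|^{1/\s})$ and $r\circ X=(rx,r^\s t)$. We write $[f]_s=\sup|f(X)-f(Y)|/|X-Y|^s$. To each $L$ we associate $P=L-\partial_t$, and we abbreviate $\dot\cG^\s=\cG^\s(\lambda,\Lambda,0)$. This class is invariant under scaling.

We fix exponents
\[
\al<\g<\g'<\min(1,\s).
\]
A constant is \emph{universal} if it depends only on $n,\lambda,\Lambda$ and a positive lower bound for the three gaps in this chain. Such constants stay bounded as $\al\to0$.

\subsection{H\"older spaces}
Fix a smooth even function $\chi(\xi,\tau)$ that equals $1$ where $\max(|\xi|,|\tau|)\le1$ and $0$ where $\max(|\xi|,|\tau|)\ge2$. For $j\in\Z$ let $S_j$ be the Fourier multiplier $\chi(2^{-j}\xi,2^{-j\s}\tau)$, and let $\Pi_j=S_j-S_{j-1}$. The spectrum of $\Pi_ju$ lies in
\[
\Omega_j=2^j\circ\{1/4\le\max(|\xi|,|\tau|)\le2\}.
\]
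For $s>0$ the space $C^s(\R^{n+1})$ is given by the norm
\[
\|u\|_s=\|S_0u\|_\infty+\sup_{j\ge1}2^{js}\|\Pi_ju\|_\infty.
\]
On a cylinder we take the infimum over all extensions. Then $C^{\s+\al}$ is the usual parabolic H\"older space, understood in the Zygmund sense in $x$ if $\s+\al$ is an integer.

We use the following standard facts, see \cite[Chapter 5]{T}. For $s<\min(1,\s)$ the norm $\|u\|_s$ is equivalent to $\|u\|_\infty+[u]_s$. Smooth cutoffs act boundedly on $C^s$, and $\|u\|_{(1-\vartheta)s}\le C\|u\|_\infty^\vartheta\|u\|_s^{1-\vartheta}$. If $g$ has spectrum in $\Omega_j$, Bernstein's inequalities give $\|Dg\|_\infty\le C2^j\|g\|_\infty$ and $\|g_t\|_\infty\le C2^{j\s}\|g\|_\infty$. Hence $[g]_s\le C2^{js}\|g\|_\infty$ for $s\le\min(1,\s)$.

\subsection{Linear estimates}

\begin{lemma}\label{basic}
Let $L$ be a L\'evy operator and $M(r)=\sup_{|\xi|\le1/r}|\psi(\xi)|$. With $C=C(n)$, we have $|\mathbf b|\le CM(1)$ and, for all $r>0$,
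\begin{gather*}
r^{-2}\tr A+\int\min(1,|y|^2/r^2)\,d\mu\le CM(r),\\
\|L\phi\|_\infty\le CM(r)\big(\|\phi\|_\infty+r^2\|D^2\phi\|_\infty\big).
\end{gather*}
\end{lemma}

\begin{proof}
By scaling let $r=1$. Averaging $\re\psi=A\xi\cdot\xi+\int(1-\cos(y\cdot\xi))\,d\mu$ over $B_1$ bounds $A$ and $\mu$. The imaginary part of $\psi$ then bounds $\mathbf b$. Taylor's formula gives the last estimate.
\end{proof}

We write $e^{sL}\phi(x)=\int\phi(x+y)\,p_s(dy)$, where $p_s$ is the probability measure with characteristic function $e^{-s\psi}$. The L\'evy operator $e^{sL}-1$ has symbol $1-e^{-s\psi}$, whose modulus is at most $s|\psi|$. So for $L\in\dot\cG^\s$,
\begin{align}\label{tails}
\mu(B_R^c)\le CR^{-\s},\qquad p_s(B_R^c)\le CsR^{-\s}.
\end{align}
The norm $\|K\|_W=\int(1+|X|^{\g'})\,d|K|$ is submultiplicative under convolution. By \eqref{tails}, every Schwartz function $\phi$ on $\R^{n+1}$ satisfies $\|P\phi\|_W\le C(\phi)$ and $\int P\phi=0$. Moreover,
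\[
\w(x,t):=(1+|x|^2)^{\g'/2}+(1+t^2)^{\g'/(2\s)}-2\quad\text{satisfies}\quad|P\w|\le C
\]
with $C$ universal. Note that $\w\ge0$, $\w(0)=0$, and $1+\w$ is comparable to $1+|X|^{\g'}$.

\begin{lemma}\label{kernel}
For $L\in\dot\cG^\s$ there is $K$, with $\|K\|_W$ universally bounded, such that $g=K*Pg$ for every bounded $g$ with spectrum in $\Omega_0$.
\end{lemma}

\begin{proof}
The multiplier of $-P$ is $m=i\tau+\psi(\xi)$, and $|m|\ge c(|\tau|+|\xi|^\s)$. Take $\hat\phi\in C_c^\infty(\R^{n+1}\setminus\{0\})$ equal to $1$ near $\Omega_0$, and $c_1>0$ such that $|m|\ge4c_1$ on its support.

Write $m=m_1+m_2$ with $m_2=\int_{B_R^c}(1-e^{iy\cdot\xi})\,d\mu$. By \eqref{tails}, for a universal $R\ge1$, $m_2$ is the Fourier transform of a measure of $W$-norm at most $c_1$. On the support of $\hat\phi$ we then have $|m_1|\ge3c_1$, and the derivatives of $m_1$ are universally bounded. So the inverse transform of $\hat\phi/m_1^{k+1}$ has $W$-norm at most $C(k+1)^{n+3}(3c_1)^{-k}$. Therefore the series
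\[
\hat K:=-\hat\phi/m=-\sum_{k\ge0}(-m_2)^k\,\hat\phi/m_1^{k+1}
\]
defines a kernel with $\|K\|_W\le C$.
\end{proof}

Let $L\in\cG^\s(\lambda,\Lambda,\beta)$ and $u\in C^s$ with $s>\s$. Lemma \ref{basic}, applied to each block $\Pi_ju$, shows that $LS_\ell u\to Lu$ uniformly as $\ell\to\infty$, with error at most $C2^{-\ell(s-\s)}\|u\|_s$. Since $Lu=\lim_{h\to0}(e^{hL}u-u)/h$, we have $Lu\le0$ wherever $u(\cdot,t)$ attains its maximum. Lemmas \ref{basic} and \ref{kernel} also give
\begin{align}\label{norms}
\|Lu\|_\al\le C\|u\|_{\s+\al},\qquad\|u\|_{\s+\al}\simeq\|u\|_\infty+[u_t]_\al+[(-\Delta)^{\s/2}u]_\al.
\end{align}
The constants in this paragraph may also depend on $\al$, $\beta$ and $s-\s$.

\begin{lemma}\label{compact}
Let $L_m\in\cG^{\s_m}(\lambda,\Lambda,\beta_m)$ with $\s_m\to\s>0$ and $\beta_m\to0$. There is $L\in\dot\cG^\s$ such that, along a subsequence, $P_m\phi\to P\phi$ in $L^1(\R^{n+1})$ for every Schwartz function $\phi$. If all $\beta_m=0$, the convergence also holds with the weight $1+|X|^\g$.
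\end{lemma}

\begin{proof}
The jumps outside $B_R$ have mass at most $C(R^{-\s_m}+\beta_m)$. The rest of $\psi_m$ is bounded in $C^1_{\rm loc}$ for fixed $R$. So a subsequence of $\psi_m$ converges locally uniformly. The limit is a L\'evy symbol, because limits of infinitely divisible laws are infinitely divisible \cite[\S\S7--8]{Sato}. By Fourier inversion $P_m\phi\to P\phi$ uniformly, and the same splitting shows that these functions are tight in $L^1$. The last claim follows from the bound for $\|P_m\phi\|_W$.
\end{proof}

\begin{lemma}\label{linliou}
Let $L\in\dot\cG^\s$, and let $g$ and all its derivatives have finite seminorm $[\,\cdot\,]_\g$. If $Pg=0$ in $\{t<-1\}$, then $g$ is constant there.
\end{lemma}

\begin{proof}
For $Y\in\R^n\times(-\infty,0]$, the function $d=g(\cdot+Y)-g$ is a solution, bounded together with its derivatives. So $d(\cdot,t)=e^{sL}d(\cdot,t-s)$ for $t<-1$ and $s>0$. The images of $p_s$ under $y\mapsto s^{-1/\s}y$ are tight by \eqref{tails}. They have uniformly Lipschitz densities, since their transforms are bounded by $e^{-\lambda|\xi|^\s}$. Thus $\|p_s(\cdot+h)-p_s\|_{L^1}\to0$ as $s\to\infty$. It follows that $d$ does not depend on $x$, and so it is constant. As $g(X+kY)=o(k)$, this constant is zero.
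\end{proof}

\subsection{Viscosity solutions}
We allow $L_a$ to depend on the point. Then $L_{a,X}$ denotes the operator frozen at $X$, and $L_au(X)=L_{a,X}u(X)$.

\begin{definition}\label{coef}
The operators $L_{a,X}\in\cG^\s(\lambda,\Lambda,\beta)$ have \emph{$C^\al$ coefficients} if, for all $a,X,Y$ and $r\in(0,1]$,
\begin{align}
\|(L_{a,X}-L_{a,Y})\phi\|_\infty&\le\beta|X-Y|^\al r^{-\s}\big(\|\phi\|_\infty+r^2\|D^2\phi\|_\infty\big),\label{H1}\\
\Big|\int\phi\,d(\mu_{a,X}-\mu_{a,Y})\Big|&\le\beta|X-Y|^\al r^{-\s}\|\phi\|_{C^\al(\R^n)}\quad\text{if }\phi=0\text{ in }B_r.\label{H2}
\end{align}
\end{definition}

As in \cite{FRRO}, the measures are compared only against regular test functions. This admits the H\"older kernels of \cite{DZ}, as well as jumps along Lipschitz vector fields $e_{a,i}(x)$. Summing \eqref{H1} over the blocks of $u$ gives
\begin{align}\label{freeze}
\|(L_{a,X}-L_{a,Y})u\|_\infty\le C|X-Y|^\al\|u\|_{\s+\al/2}.
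\end{align}

\begin{definition}
A bounded continuous function $u$ on $\R^n\times(-1,0]$ is a \emph{viscosity subsolution} of \eqref{eq} if the following holds. Let a smooth $\varphi$ touch $u$ from above at $X=(x,t)$ in a cylinder $B_r(x)\times(t-r,t]\subset Q_1$, and extend $\varphi$ by $u$ outside this cylinder. Then $\varphi_t\le\inf_a(L_a\varphi+f_a)$ at $X$, the time derivative being taken from the left. Supersolutions are defined symmetrically, and a \emph{solution} is both.
\end{definition}

\section{Equations for $L_au$ in the whole space}\label{eqLu}

A blow-up limit $u$ is only defined modulo polynomials. We therefore describe it through its blocks $u_j=\Pi_ju$ and the functions $v_a=P_au+f_a$.

\begin{definition}\label{entire}
An \emph{entire solution} consists of operators $L_a\in\dot\cG^\s$ and of functions $v_a$ and $u_j$, $j\in\Z$, on $\R^{n+1}$ such that:
\begin{enumerate}
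\item $u_j$ has spectrum in $\Omega_j$, and $U:=\sup_j2^{j(\s+\al)}\|u_j\|_\infty<\infty$;
\item $\sup_a[v_a]_\al<\infty$, and $\Pi_jv_a=P_au_j$ for all $a$ and $j$;
\item $\inf_av_a(X)=0$ for every $X$.
\end{enumerate}
\end{definition}

For $k\in\Z$ and $Y\in\R^{n+1}$, the functions
\begin{align}\label{rescale}
2^{k(\s+\al)}u_{j+k}(Y+2^{-k}\circ X),\qquad2^{k\al}v_a(Y+2^{-k}\circ X)
\end{align}
form an entire solution for the rescaled operators, with the same $U$.

In this section we fix an entire solution with $U\le1$. The constants $C,\theta,\kappa$ are positive and universal. We have
\begin{align}\label{blocks}
\|\Pi_jv_a\|_\infty\le C2^{-j\al},\qquad[S_jv_a]_\g\le C2^{j(\g-\al)}.
\end{align}
The first bound is Lemma \ref{basic}. The second follows by summing Bernstein's inequality over the blocks below $j$, since $[S_iv_a]_\g\le C2^{i(\g-\al)}[v_a]_\al\to0$ as $i\to-\infty$. Also, $S_\ell v_a\to v_a$ as $\ell\to\infty$, uniformly in $X$ and $a$.

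We average with the probability densities
\[
\nu(x,t)=c(1+|x|^2+t^2)^{-n-3},\qquad\nu_j(X)=2^{j(n+\s)}\nu(2^j\circ X).
\]

\begin{lemma}\label{small}
For all $a,b,j,X,Y$,
\[
\big(2^{j\s}|u_j|+|\Pi_jv_b|\big)(X+2^{-j}\circ Y)\le C2^{-j\al}\big(2^{j\al}\nu_j*v_a(X)\big)^\theta(1+|Y|^{\g'}).
\]
\end{lemma}

\begin{proof}
By \eqref{rescale} let $j=0$ and $X=0$. Put $\e=\nu*v_a(0)$. The kernel of $\Pi_0$ at $Y-Z$ is bounded by $C\nu(Z)/\nu(Y)$. As $v_a\ge0$, this and \eqref{blocks} give
\[
|\Pi_0v_a(Y)|\le C\min\{1,\e/\nu(Y)\}\le C\e^\theta(1+|Y|^{\g'}),\qquad\theta=\frac{\g'}{4(n+3)}.
\]
A bound of this form survives convolution with kernels of bounded $W$-norm. Now $u_0=K*\Pi_0v_a$ by Lemma \ref{kernel}, and $\Pi_0v_b=(P_b\phi)*u_0$ with $\hat\phi=1$ near $\Omega_0$.
\end{proof}

The next lemma says that $P_av_b=P_bv_a$ and that each $v_b$ is a subsolution. For two second order operators, this identity underlies the transmission formulation in \cite{CDS,FR}.

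\begin{lemma}\label{sub}
\begin{enumerate}
\item $(P_a\phi)*v_b=(P_b\phi)*v_a$ for every Schwartz function $\phi$.
\item Given $b$ and $\e>0$, there are a smooth $w$ and a number $M$ such that
\[
|w-v_b|\le\e,\qquad P_aw\ge-\e-Mv_a\quad\text{for all }a.
\]
In particular $\sup_aP_aw\ge-\e$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $(P_a\phi)*\Pi_jv_b=\phi*P_aP_bu_j$ is symmetric in $a$ and $b$. Sum over $-\ell<j\le\ell$ and let $\ell\to\infty$. The term $(P_a\phi)*S_{-\ell}v_b$ tends to zero, because $\int P_a\phi=0$ and $[S_{-\ell}v_b]_\g\to0$. This proves (1).

Let $T_sg(\cdot,t)=e^{sL_b}g(\cdot,t-s)$ be the semigroup generated by $P_b$, and let $w=\frac1s\int_0^sT_\tau S_\ell v_b\,d\tau$. By \eqref{tails}, $|w-v_b|\le\e$ for $s$ small and all large $\ell$. By (1) and $v_a\ge0$,
\begin{align*}
P_aw=\frac1s\int_0^sT_\tau P_bS_\ell v_a\,d\tau&=\frac{T_sS_\ell v_a-S_\ell v_a}s\ge-\frac{v_a+2\|S_\ell v_a-v_a\|_\infty}s.
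\end{align*}
It remains to fix $s$ and take $\ell$ large.
\end{proof}

We come to the main step.

\begin{lemma}[Bound by averages]\label{hartogs}
For every $b$ and every integer $J\ge0$ there are a point $X$ and an index $a$ such that
\[
v_b(0)+\w(X)\le S_Jv_b(X)+C2^{-\kappa J},\qquad\nu_J*v_a(X)\le C2^{-\kappa J}.
\]
\end{lemma}

\begin{proof}
Take $w$ and $M$ from Lemma \ref{sub} with $\e=2^{-J}$. Take $J'>J$ with $|v_b-S_{J'}v_b|\le2^{-J}$. Define
\[
g=\sum_{j=1}^\ell u_j,\qquad h=\sum_{i=J}^{J'}2^{i\g/2}(\nu_i*g-g).
\]
Since $[g]_\g\le C$, we have $|h|\le C2^{-J\g/2}$. Moreover $P_ag=S_\ell v_a-S_0v_a$, and $|\nu_i*S_0v_a-S_0v_a|\le C2^{-i\g}$ by \eqref{blocks}. Fix $\ell$ large. With $M'=\sum_{i=J}^{J'}2^{i\g/2}$, we get for every $a$
\[
P_ah\ge\sum_{i=J}^{J'}2^{i\g/2}\nu_i*v_a-M'v_a-C.
\]
As $\al<\g'$, the smooth function $w+h-\w$ attains its maximum at some $X$. There $P_a(w+h)\le P_a\w\le C$, so
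\[
\sum_{i=J}^{J'}2^{i\g/2}\nu_i*v_a(X)\le C+(M+M')v_a(X)\quad\text{for all }a.
\]
Choose $a$ with $(M+M')v_a(X)\le1$. Then $\nu_i*v_a(X)\le C2^{-i\g/2}$ for $J\le i\le J'$. For these $i$, Lemma \ref{small} gives $|\Pi_iv_b(X)|\le C2^{-\kappa i}$ with $\kappa=\theta\g/2$. Summing over $i$,
\[
v_b(X)\le S_Jv_b(X)+C2^{-\kappa J}.
\]
Finally, comparing $w+h-\w$ at $0$ and at $X$ gives $v_b(0)+\w(X)\le v_b(X)+C2^{-J\g/2}$.
\end{proof}

\begin{corollary}\label{growth}
For every $b$,
\[
0\le v_b(X)\le C\big(\nu*v_b(0)+1+|X|^\g\big).
\]
For every $\e>0$ there is $R$, depending only on $\e$ and universal constants, such that $\nu*v_b(0)\le2\sup_{|X|\le R}v_b+\e$.
\end{corollary}

\begin{proof}
Lemma \ref{hartogs} with $J=0$ and \eqref{blocks} give
\[
v_b(0)\le S_0v_b(0)+\sup_X\big(C|X|^\g-\w(X)\big)+C\le S_0v_b(0)+C.
\]
By translation, $v_b\le S_0v_b+C$ everywhere. The first claim now follows from \eqref{blocks} and $S_0v_b(0)\le C\nu*v_b(0)$. For the second, use the first to bound $\int_{|X|>R}\nu v_b$, and absorb the resulting small multiple of $\nu*v_b(0)$.
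\end{proof}

\section{The Liouville theorem}\label{liouv}

We start with a barrier that tolerates one-sided jumps and critical drift.

\begin{lemma}\label{barrier}
Given $\rho\in(0,1]$ and $V\ge0$, there are $\s_1<1$, $c,K>0$ and a smooth bounded function $\zeta\le1$ on $\R^n$, with $\{\zeta>0\}=B_\rho$, such that
\[
L\zeta-V|D\zeta|+K\zeta\ge c\quad\text{in }B_\rho
\]
for all $\s\in[\s_1,2]$ and $L\in\dot\cG^\s$.
\end{lemma}

\begin{proof}
After scaling and enlarging $V$ we may take $\rho=1$. Let $\zeta=e^{-p|x|^2}-e^{-p}$ with $p$ large. The function $H(s)=\min(s^2,|s|)$ is Lipschitz, and $e^s-1-s\ge H(s)/3$. We use this with $s=-2px\cdot y-p|y|^2$. For $1/2\le|x|\le1$ and $\hat x=x/|x|$, Lemma \ref{basic} gives
\[
e^{p|x|^2}L\zeta(x)\ge p^2A\hat x\cdot\hat x+\frac13\int_{B_1}H(p\hat x\cdot y)\,d\mu-Cp.
\]
On the other hand, for $q\ge1$,
\[
\lambda q^\s\le\re\psi(q\hat x)\le q^2A\hat x\cdot\hat x+2\int_{B_1}\min\big(1,q^2(\hat x\cdot y)^2\big)\,d\mu+C.
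\]
Multiply by $p/q^2$ and integrate over $q\in(1,p)$. Since $p\int_0^p\min(q^{-2},s^2)\,dq\le2H(ps)$, we obtain
\[
e^{p|x|^2}L\zeta(x)\ge p\Big(\frac\lambda{12}\int_1^pq^{\s-2}\,dq-C\Big),\qquad C=C(n,\Lambda).
\]
If $\s\ge\s_1:=1-1/\log p$, the integral is at least $e^{-1}\log p$. So for $p$ large, $L\zeta-V|D\zeta|\ge c$ in $B_1\setminus B_{1/2}$. A large $K$ then takes care of $B_{1/2}$.
\end{proof}

\begin{theorem}\label{liouville}
There is $\bar\al=\bar\al(n,\lambda,\Lambda)\in(0,1/2]$ such that, if $0<\al<\al_*(\s)$, every entire solution has $U=0$.
\end{theorem}

\begin{proof}[Proof when $\s+\al<1$]
We may assume $U\le1$. For $h\in\R^n$ and $\delta\ge0$ let
\[
\cD g=g(\cdot+(h,0))-g+\delta(\nu*g-g),\qquad W_\ell=\sum_{|j|\le\ell}\cD u_j.
\]
Since $\nu$ is even, $\|\cD u_j\|_\infty\le C(h,\delta)2^{-j(\s+\al)}\min(1,2^j+2^{2j\s})$. As $\s+\al<\min(1,2\s)$, the sums $W_\ell$ converge uniformly to a bounded function $W$. By \eqref{blocks}, uniformly in $X$ and $a$,
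\begin{align}\label{PW}
P_aW_\ell\to\cD v_a\ge\delta\,\nu*v_a-(1+\delta)v_a.
\end{align}

Let $\delta>0$, and let $X_\ell$ maximize $W_\ell-\w/\ell$. Then $W(X_\ell)\to\sup W$, and $P_aW_\ell(X_\ell)\le C/\ell$ for all $a$. Choose $a_\ell$ with $v_{a_\ell}(X_\ell)\to0$. By \eqref{PW}, $\nu*v_{a_\ell}(X_\ell)\to0$. Since $\nu_j\le C(j)\nu$, Lemma \ref{small} yields $\cD u_j(X_\ell)\to0$ for each $j$. Hence $\sup W=0$.

Letting $\delta\to0$, we get $W\le0$ for $\delta=0$ too. Replacing $h$ by $-h$ shows that $W=0$ in this case. By \eqref{PW}, tested against Schwartz functions, no $v_a$ depends on $x$. By Lemma \ref{kernel} the same holds for $u_j$. So $\Pi_jv_a=-\partial_tu_j$ does not depend on $a$, and the $v_a$ differ by constants. As $\inf_av_a=0$, they are all constant. Lemma \ref{kernel} now gives $u_j=0$.
\end{proof}

\begin{proof}[Proof when $\s+\al\ge1$]
Suppose that no $\bar\al$ works. Then there are entire solutions with $U>0$, $\al_m\to0$ and $\s_m\ge1-\al_m$. We pass to subsequences freely, so that $\s_m\to\s\in[1,2]$, and we often omit the index $m$. With $\g=1/4$ and $\g'=1/2$, universal constants do not depend on $m$. Weak convergence will mean weak-$*$ convergence in $L^\infty_{\rm loc}$.

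\medskip
\textbf{Step 1:} Normalization.

The quantity
\[
E=\sup_{Y,\ k\in\Z}\ 2^{k\al}\inf_a\sup_{|X-Y|\le2^{-k}}v_a(X)
\]
is finite by Definition \ref{entire}, and it is invariant under \eqref{rescale}. We claim that $E\ge c_0U$ for a universal $c_0>0$. To see this, normalize so that $U=1$ and $|u_0(0)|\ge1/2$. Lemma \ref{small} gives $\nu*v_a(0)\ge c$ for every $a$. By Corollary \ref{growth}, $\sup_{|X|\le R}v_a\ge c/4$ for a universal $R$, which proves the claim.

Multiply each solution by a positive constant so that $E=c_0$. Then $U\le1$. By \eqref{rescale} we may also assume that
\begin{align}\label{extremal}
\inf_a\sup_{|X|\le1}v_a\to c_0\quad\text{as }m\to\infty.
\end{align}
Take powers of two $R_m\to\infty$ with $R_m^{\al_m}\to1$. By the definition of $E$, there are indices $b_m$ with $v_{b_m}\le c_0+o(1)$ for $|X|\le R_m$. Corollary \ref{growth} gives $v_{b_m}\le C(1+|X|^\g)$ everywhere. Hence there are positive $\e_m\to0$ and, by \eqref{extremal}, points $Z_m\to Z=(z,t_0)$ with $|Z_m|\le1$, such that
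\begin{align}\label{touch}
v_{b_m}\le c_0+\e_m(1+\w)\ \text{ in }\R^{n+1},\qquad v_{b_m}(Z_m)\to c_0.
\end{align}
Let $v\le c_0$ be the weak limit of $v_{b_m}$.

\medskip
\textbf{Step 2:} Let $v_{a_m}\le C'(1+|X|^\g)$ converge weakly to $\bar v$, and let $Y$ be a Lebesgue point of $\bar v$ with respect to parabolic cylinders. Then
\[
\limsup_m v_{a_m}(Y_m)\le\bar v(Y)\quad\text{whenever }Y_m\to Y.
\]

Fix $k,J\ge0$. Lemma \ref{hartogs}, applied to the rescaling \eqref{rescale} at $Y_m$, gives points $X_m$ with
\begin{align}\label{scaled}
v_{a_m}(Y_m)+2^{-k\al_m}\w(X_m)\le S_{k+J}v_{a_m}(Y_m+2^{-k}\circ X_m)+C2^{-\kappa J}.
\end{align}
The right side is at most $C''(1+|X_m|^\g)$, with $C''$ independent of $k,J,m$. So $|X_m|\le R$ for large $m$, with $R$ independent of $k$ and $J$. By weak convergence,
\[
\limsup_mv_{a_m}(Y_m)\le\sup_{|X|\le R}S_{k+J}\bar v(Y+2^{-k}\circ X)+C2^{-\kappa J}.
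\]
As $k\to\infty$ with $J$ fixed, the supremum tends to $\bar v(Y)$. Then let $J\to\infty$.

\medskip
\textbf{Step 3:} $v=c_0$ almost everywhere in $\{t<-1\}$.

Otherwise $v(y,s)<c_0$ at some Lebesgue point with $s<-1$. By Step 2 there are $\rho,\eta\in(0,1)$ such that $v_{b_m}\le c_0-\eta$ on $B_\rho(y)\times\{s\}$ for large $m$. Let $\mathbf v=(z-y)/(t_0-s)$, take $\zeta$ and $K$ from Lemma \ref{barrier} with $V=|\mathbf v|$, and put
\[
\Psi(x,t)=e^{-K(t-s)}\zeta\big(x-y-(t-s)\mathbf v\big).
\]
Then $\Psi(Z)>0$. For large $m$ and all $a$, we have $P_a\Psi\ge c'>0$ on the bounded set $\{\Psi>0,\ s\le t\le1\}$.

Let $w$ approximate $v_{b_m}$ as in Lemma \ref{sub}, with $\e=\e_m$, and consider
\[
F=w+\eta\Psi-c_0-\e_m(2+\w)\quad\text{in }\{s\le t\le1\}.
\]
By \eqref{touch} and the choice of $\rho$ and $\eta$, we have $F\le0$ where $\Psi\le0$ and where $t=s$. Also $F(Z_m)>0$ for large $m$. So $F$ attains its maximum at a point with $\Psi>0$ and $t>s$. There $0\ge\sup_aP_aF\ge\eta c'-C\e_m$, which is false for large $m$.

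\medskip
\textbf{Step 4:} There are $a_m$ such that $v_{a_m}\le C'(1+|X|^\g)$ and the weak limit $\bar v$ of $v_{a_m}$ equals a constant $c_1\le c_0/2$ in $\{t<-1\}$.

Fix $J$ so that $C2^{-\kappa J}\le c_0/4$ in Lemma \ref{hartogs}. Apply that lemma to $v_{b_m}$ as in \eqref{scaled}, with $Y_m=(0,-3)$ and $k$ fixed and large. The points $X_m'=Y_m+2^{-k}\circ X_m$ then stay in a bounded subset of $\{t\le-2\}$. The second conclusion of the lemma provides $a_m$ with
\begin{align}\label{comp}
\nu_{k+J}*v_{a_m}(X_m')\le c_0/4.
\end{align}
In particular $\nu*v_{a_m}(0)$ is bounded, and Corollary \ref{growth} gives the growth bound.

By Lemma \ref{compact}, $P_{b_m}$ and $P_{a_m}$ have limits $P$ and $\bar P$. By Lemma \ref{sub}(1),
\[
(P\phi)*\bar v=(\bar P\phi)*v.
\]
Take $\phi\in C_c^\infty(\{t>0\})$. By Step 3 the right side vanishes for $t<-1$, so $g=\phi*\bar v$ solves $Pg=0$ there. Since $\phi$ is smooth, \eqref{blocks} gives $[\phi*\Pi_jv_{a_m}]_\g\le C(\phi)2^{-j}$ for $j\ge1$ and $[\phi*S_0v_{a_m}]_\g\le C(\phi)$. So $[g]_\g<\infty$, and the same holds for the derivatives of $g$. By Lemma \ref{linliou}, $g$ is constant in $\{t<-1\}$. As $\phi$ is arbitrary, $\bar v$ equals a constant $c_1$ there.

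At least half of the mass of the average in \eqref{comp} lies in $\{t<-1\}$, and $\bar v\ge0$. Therefore $c_1\le c_0/2$.

\medskip
\textbf{Step 5:} Conclusion.

By Step 2 and the growth bound, after enlarging $\e_m\to0$ we have
\[
v_{a_m}\le c_0/2+\e_m(1+\w)\quad\text{on }\{t=-2\}.
\]
Let $w$ approximate $v_{a_m}$ as in Lemma \ref{sub}, with $\e=\e_m$, and set
\[
F=w-c_0/2-\e_m\big(2+\w+C_1(t+2)\big).
\]
Then $F\le0$ on $\{t=-2\}$, and $F\to-\infty$ as $|x|\to\infty$. For a large universal $C_1$ we have $\sup_aP_aF>0$ everywhere. So $F$ has no positive maximum in $\{-2\le t\le1\}$. Hence $\sup_{|X|\le1}v_{a_m}\le c_0/2+o(1)$, which contradicts \eqref{extremal}.
\end{proof}

\section{Interior regularity}\label{reg}

Put $\lambda'=\min(1/4,\lambda/2)$ and $\Lambda'=3\Lambda+1$. From now on $\bar\al$ is the exponent of Theorem \ref{liouville} for $(n,\lambda',\Lambda')$, and $0<\al<\al_*(\s)$. Constants may depend on the quantities listed in Theorem \ref{main}. In the first two results the data are defined on all of $\R^{n+1}$.

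\begin{proposition}\label{apriori}
Let $L_{a,X}\in\cG^\s(\lambda',\Lambda',\beta)$ satisfy \eqref{H1}. If $u\in C^{\s+\al}(\R^{n+1})$ solves $u_t=\inf_a(L_au+f_a)$, then
\[
\|u\|_{\s+\al}\le C\big(\|u\|_\infty+\sup_a[f_a]_\al\big).
\]
\end{proposition}

\begin{proof}
Otherwise there are equations of orders $\s_m\to\s$, with $\al<\al_*(\s)$, and solutions with
\[
\|u^m\|_{\s_m+\al}=1,\qquad\|u^m\|_\infty+\sup_a[f^m_a]_\al\to0.
\]
By interpolation $\|u^m\|_{\s_m+\al/2}\to0$. There are $j_m\to\infty$ and $X_m$ such that, with $r=2^{-j_m}$, the functions
\[
u_j^m(X)=r^{-\s_m-\al}(\Pi_{j+j_m}u^m)(X_m+r\circ X)
\]
satisfy $|u_0^m(0)|\ge1/2$. They also satisfy $|u_j^m|\le2^{-j(\s_m+\al)}$ for $j>-j_m$. Define
\[
v_a^m(X)=r^{-\al}\big(L^m_{a,X_m}u^m-u^m_t+f^m_a(X_m)\big)(X_m+r\circ X).
\]
By \eqref{norms}, $[v_a^m]_\al\le C$. The equation and \eqref{freeze} give $|\inf_av_a^m(X)|\le o(1)|X|^\al$. Finally $\Pi_jv_a^m=\tilde P_a^mu_j^m$, where the rescaled frozen operators belong to $\cG^{\s_m}(\lambda',\Lambda',r^{\s_m}\beta)$.

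Let $(Y_i)$ be a dense sequence in $\R^{n+1}$. Choose indices $a(i,m)$ with $v^m_{a(i,m)}(Y_i)\to0$. Along a diagonal subsequence, all $u_j^m$ and $v^m_{a(i,m)}$ converge locally uniformly, and the corresponding operators converge as in Lemma \ref{compact}. The limits $v_i$ are non-negative and equicontinuous, and $v_i(Y_i)=0$. So $\inf_iv_i\equiv0$. The relation between blocks passes to the limit, because $\tilde P^m_au_j^m=(\tilde P_a^m\phi)*u_j^m$ when $\hat\phi=1$ near $\Omega_j$. We obtain an entire solution with $|u_0(0)|\ge1/2$, contrary to Theorem \ref{liouville}.
\end{proof}

To construct classical solutions we adapt the regularization of \cite{CS}, in which all the operators are given the same small jumps.

\begin{proposition}\label{exist}
Let $L_{a,X}\in\cG^\s(\lambda,\Lambda,\beta)$ satisfy \eqref{H1} and have L\'evy measures supported in $B_1$. Let $N\ge1$ and $F=\sup_a[f_a]_\al+\|\inf_af_a\|_\infty<\infty$. Then
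\[
w_t+Nw=\inf_a(L_aw+f_a)\quad\text{in }\R^{n+1}
\]
has a solution with $\|w\|_\infty\le F/N$ and $\|w\|_{\s+\al}\le CNF$.
\end{proposition}

\begin{proof}
Assume first that the data are periodic in all variables. Any periodic solution in $C^{\s+\al}$ satisfies the two bounds, even for operators as in Proposition \ref{apriori}. The first bound is the maximum principle. The second follows from that proposition and $\|w\|_\al\le C\|w\|_\infty^{1/2}\|w\|_{\s+\al}^{1/2}$.

\medskip
\textbf{Step 1:} Regularization.

If $\s<2$, let $H^\e$ be the L\'evy operator with symbol $h^\e=(\e^{-2/\s}+|\xi|^2)^{\s/2}-\e^{-1}$, and put
\[
L^\e=H^\e+\e^{-1}(e^{\e L}-1).
\]
We have
\[
(|\xi|^\s-\e^{-1})^+\le h^\e\le|\xi|^\s,\qquad\e^{-1}\re(1-e^{-\e\psi})\ge\tfrac12\min(\e^{-1},\re\psi).
\]
Treating $|\xi|^\s\ge2/\e$ and $|\xi|^\s<2/\e$ separately, we find $L^\e\in\cG^\s(\lambda',\Lambda',\beta)$.

If $\s=2$, then $A\ge\lambda I$, because $\psi(q\xi)/q^2\to A\xi\cdot\xi$ as $q\to\infty$. In this case we put $L^\e=\lambda\Delta+\e^{-1}(e^{\e(L-\lambda\Delta)}-1)$, which lies in the same class.

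Condition \eqref{H1} is preserved, since any two L\'evy operators satisfy
\[
\e^{-1}(e^{\e L}-e^{\e L'})=(L-L')\int_0^1e^{\e(sL+(1-s)L')}\,ds.
\]
Moreover $\|L^\e w-Lw\|_\infty\to0$, uniformly in $L$ and for $w$ in bounded subsets of $C^{\s+\al}$. It suffices to check this for $g=S_\ell w$. There it follows from $\|\e^{-1}(e^{\e L}-1)g-Lg\|_\infty\le\e\|L^2g\|_\infty$, from Lemma \ref{basic}, and from the fact that $h^\e\to0$ locally uniformly.

\medskip
\textbf{Step 2:} The regularized equation.

Let $L_0$ be one of the frozen operators $L^\e_{a,X}$. The resolvent
\[
\mathcal Rg(\cdot,t)=\int_0^\infty e^{-Ns}e^{sL_0}g(\cdot,t-s)\,ds
\]
is bounded from $C^\al$ to $C^{\s+\al}$, by Proposition \ref{apriori} applied to $\mathcal RS_\ell g$. The operators $L^\e_{a,X}-L_0$ are convolutions with measures of mass at most $2/\e$. So, by \eqref{freeze}, the map
\[
\mathcal Tw=\mathcal R\inf_a\big((L_a^\e-L_0)w+f_a\big)
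\]
sends bounded sets of $C^{\s+\al/2}$ to bounded sets of $C^{\s+\al}$. It is also Lipschitz for the uniform norm. Hence it is continuous and compact on the periodic functions in $C^{\s+\al/2}$.

If $w=\tau\mathcal Tw$ with $\tau\in[0,1]$, then $w$ solves our equation with the operators $(1-\tau)L_0+\tau L_a^\e$ and the data $\tau f_a$. So it obeys the two bounds. By the Leray--Schauder theorem \cite[Theorem 11.3]{GT}, a continuous compact map for which all such $w$ form a bounded set has a fixed point. Letting $\e\to0$ settles the periodic case.

\medskip
\textbf{Step 3:} General data.

Compose the data, in each coordinate, with the $1$-Lipschitz $4R$-periodic function that is the identity on $[-R,R]$. A subsequence of the resulting solutions $w_R$ converges locally uniformly to some $w$ as $R\to\infty$. They are bounded in $C^{\s+\al}$ and the jumps are bounded, so $L_aw_R\to L_aw$ locally uniformly, uniformly in $a$. Hence $w$ is a solution.
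\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that the bracket in \eqref{est} is at most $1$. Touching $u$ from above and from below by fixed smooth functions, and using $[f_a]_\al\le1$, we get $|\inf_af_a|\le C$.

\medskip
\textbf{Step 1:} Reduction to short jumps.

Fix an integer $k\ge18/\al$ and let $\rho=1/(20k)$. Take a cutoff $\zeta_0\in C_c^\infty(B_\rho)$ equal to $1$ in $B_{\rho/2}$. Subtract from $L_au$ the term
\[
\int\big(u(x+y,t)-u(x,t)\big)(1-\zeta_0(y))\,\mu_{a,X}(dy)
\]
and add it to $f_a$. By Lemma \ref{basic} and \eqref{H2}, this term is bounded in $C^\al(Q_1)$.

The new operators, still called $L_a$, have L\'evy measures supported in $B_\rho$. At the origin they act on $\phi$ as the old ones act on $\zeta_0(\phi-\phi(0))$, and their symbols have changed by a bounded amount. So they satisfy \eqref{class} and \eqref{H1} with a larger $\beta$, which does not affect $\bar\al$. Composing with the projection onto $\overline{Q_{0.9}}$, we extend the operators and the $f_a$ from this cylinder to $\R^{n+1}$. Let $\bar u$ be the same extension of $u$.

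\medskip
\textbf{Step 2:} Approximation by classical solutions.

For $N\ge1$, Proposition \ref{exist} gives a solution $w=w_N$ of
\begin{align}\label{pen}
w_t-\inf_a(L_aw+f_a)=N(\bar u-w),
\end{align}
with $\|w\|_\infty\le C$ and $\|w\|_{\s+\al}\le CN^2$. Let $d(r)=\sup_{Q_r}|u-w|$. We claim that
\[
d(r-2\rho)\le Cd(r)/N\quad\text{for }0.8\le r\le0.9.
\]
We may assume $d(r)>0$. Take a smooth $\zeta$ with values in $[0,3]$, equal to $0$ on $Q_{r-2\rho}$ and to $3$ on $\{t\le0\}\setminus Q_{r-\rho}$. For large $\ell$, the maximum of $u-S_\ell w-d(r)\zeta$ over $\overline{Q_r}$ is attained at some $X\in Q_{r-\rho}$. The jumps from $X$ stay in $Q_r$. So the subsolution property and \eqref{pen} give $N(u-w)(X)\le Cd(r)+o(1)$ as $\ell\to\infty$. Since $u-w\le(u-w)(X)+o(1)$ in $Q_{r-2\rho}$, this bounds $u-w$ from above. The lower bound is symmetric.

Iterating the claim $k$ times,
\begin{align}\label{close}
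|u-w_N|\le CN^{-k}\quad\text{in }Q_{0.8}.
\end{align}

\medskip
\textbf{Step 3:} The solution is classical.

Let $\mathcal Eg=g$ for $t\le0$, and $\mathcal Eg(x,t)=3g(x,-t)-2g(x,-2t)$ for $t>0$. By \eqref{norms}, $\mathcal E$ is bounded on $C^{\s+\al}$. Take a cutoff $\eta$ equal to $1$ on $Q_{0.7}$ and to $0$ on $\{t\le0\}\setminus Q_{0.8}$. By \eqref{close} and interpolation with $\vartheta=\frac\al{2(\s+\al)}\ge\frac\al6$,
\[
\|\mathcal E(\eta w_{2N})-\mathcal E(\eta w_N)\|_{\s+\al/2}\le CN^{2-k\al/6}\le C/N.
\]
So along powers of two, $\mathcal E(\eta w_N)$ converges in $C^{\s+\al/2}$ to $\tilde u=\mathcal E(\eta u)$, and $\|\tilde u\|_{\s+\al/2}\le C$. By \eqref{pen} and \eqref{close},
\[
\tilde u_t=\inf_a(L_a\tilde u+f_a)\quad\text{pointwise in }Q_{0.6}.
\]
This equation is unchanged if we replace $f_a$ by $\min(f_a,C)$ with $C$ large. So we may assume $\|f_a\|_\al\le C$.

\medskip
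\textbf{Step 4:} The full exponent.

Now take a cutoff $\eta\ge0$ equal to $1$ on $Q_{1/2}$ and to $0$ on $\{t\le0\}\setminus Q_{0.6}$. For $t\le0$ the function $z=\eta\tilde u$ solves
\begin{align}\label{loc}
z_t+z=\inf_a(L_az+g_a),\qquad g_a=\eta f_a+(\eta+\eta_t)\tilde u+\eta L_a\tilde u-L_a(\eta\tilde u).
\end{align}
We claim that $\|g_a\|_\al\le C$. For a frozen operator, $L(\eta g)-\eta Lg=gL\eta+\Gamma(\eta,g)$, where
\[
\Gamma(\eta,g)=2AD\eta\cdot Dg+\int(\eta(x+y)-\eta(x))(g(x+y)-g(x))\,d\mu.
\]
Let $g=\Pi_j\tilde u$ with $j\ge1$, or $g=S_0\tilde u$ with $j=0$. The Cauchy--Schwarz inequality and Lemma \ref{basic} give $|\Gamma(\eta,g)|\le C2^{j\s/2}\|g\|_\infty$. Applying this also to the first derivatives, we get
\[
\|\Gamma(\eta,g)\|_\al\le C2^{j(\s/2+\al)}\|g\|_\infty\le C2^{-j(\s-\al)/2}.
\]
This is summable in $j$. Together with \eqref{freeze} it proves the claim.

By Proposition \ref{exist}, equation \eqref{loc} has a solution $w$ in $\R^{n+1}$ with $\|w\|_{\s+\al}\le C$. Let $M=\sup_{t\le0}(z-w)$ and $\delta>0$. Add to $z-w$ a bump of height $2\delta$ and unit width, centered at a point with $t\le0$ where $z-w>M-\delta$. The sum attains its maximum over $\{t\le0\}$. At that point, the equations give $M-\delta\le z-w\le C\delta$. So $M\le0$, and by symmetry $z=w$ for $t\le0$. Thus $u=w$ in $Q_{1/2}$, which proves \eqref{est}.
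\end{proof}

\begin{remark}\label{recover}
The operators of \cite{CD} satisfy \eqref{class} with constants independent of $\s\in[1,2)$. To recover the estimate proved there, apply Theorem \ref{main} in smaller cylinders to $\eta u$, where $\eta$ is a spatial cutoff and $f_a=L_a((1-\eta)u)$. For those kernels, $\eta u$ is H\"older continuous by \cite{CD3}. The functions $f_a$ are H\"older in $x$ as soon as the kernels have one derivative. They are H\"older in $t$ as soon as $u$ is H\"older in time with values in $L^1(\min(1,|y|^{-n-\s})dy)$.
\end{remark}

\section{Counterexamples}\label{examples}

We construct the examples for $n=1$. In higher dimensions, add the fractional Laplacian of order $\s$ in the other variables. We write
\[
\delta^2_y\phi(x)=\phi(x+y)+\phi(x-y)-2\phi(x).
\]

\begin{proof}[Proof of Theorem \ref{sharp}]
(1) The function $u=\cos(x\cdot\xi-t\operatorname{Im}\psi(\xi))$ solves $u_t-Lu=\re\psi(\xi)\,u$. For large $|\xi|$, estimate \eqref{est} gives $|\xi|^{\s+\al}\le C|\xi|^\al(1+\re\psi(\xi))$.

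In the remaining examples the jumps are bounded, so the solutions can be truncated far from the origin.

(2) Let $L_\pm\phi(x)=\int_0^1(\phi(x\pm y)-\phi(x))y^{-1-\s}dy$. These operators satisfy \eqref{class}. We have $L_\pm(-|x|)\ge-1/(1-\s)$, with equality for $\pm x\ge0$. So $u=-|x|-t/(1-\s)$ solves $u_t=\min(L_+u,L_-u)$. For the second claim take $f_\pm=\pm(t+1/4)$ and $u$ independent of $x$.

(3) Let $p=\s+\al\in(1,2)$, $h(x)=|x|^p$ and $L_0\phi=\int_0^2\delta^2_y\phi\;y^{-1-\s}dy$. Since $p<2$, we have $\delta^2_yh(x)<\delta^2_yh(0)$ for $x,y\ne0$. By homogeneity,
\[
\int_0^\infty\big(\delta^2_yh(x)-\delta^2_yh(0)\big)y^{-1-\s}dy=-c|x|^\al,\qquad c>0.
\]
Hence $L_0h=-c|x|^\al+g(x)$, with $g$ Lipschitz on $[-1,1]$.

The function $h(x+1)-h(x)-h'(x)$ is bounded. For small $x\le0$ it equals $1+p|x|^{p-1}+O(|x|)$. So for a small $\e>0$ the function
\[
G(x)=h(x+1)-h(x)-h'(x)-\e c|x|^\al
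\]
attains its maximum at some $x_*\ne0$. For $0<|z|\le1/|x_*|$ put
\begin{align*}
L_z\phi(x)&=|z|^{-\s}\big(\phi(x+z)-\phi(x)-z\phi'(x)\big)+\e L_0\phi(x),\\
f_z&=|z|^\al G(x_*)+\e g.
\end{align*}
Since $|e^{is}-1-is|\le2|s|^\s$, these operators satisfy \eqref{class} uniformly in $z$. Moreover
\[
L_z(-h)+f_z=|z|^\al\big(G(x_*)-G(x/z)\big)\ge0.
\]
For $|x|<1$ the infimum over $z$ is zero: take $z=x/x_*$ if $x\ne0$, and let $z\to0$ if $x=0$.
\end{proof}

The idea behind Theorem \ref{noKS} is that jumps of size $q^{-i}$ can steer the $i$-th digit of $x$ in base $q$ without disturbing the later ones. We split the digits into two types and always steer toward the type that dominates. The dominant type then persists for a very long time.

\begin{proof}[Proof of Theorem \ref{noKS}]
\textbf{Step 1:} The operators.

The sets $G^+=(0,0.3)\cup(0.4,0.6)$ and $G^-=(0.3,0.4)\cup(0.6,1)$ are open and disjoint, and $G^++G^+=G^-+G^-=\R/\Z$. By compactness there are $\e_0>0$ and smooth $1$-periodic functions $\phi^\pm\ge0$, with $\phi^++\phi^-=1$, that have the following property. For each $\theta\in\R$ and each sign, there is $y\in[1,2]$ such that $\phi^\pm$ vanishes within distance $\e_0$ of both $\theta+y$ and $\theta-y$.

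Let $q>\max(16,1/\e_0)$ be a large integer, depending only on $\s$. Rounding $y$, we find an element of $\mathcal Y=[1,2]\cap q^{-1}\Z$ with $\phi^\pm(\theta+y)=\phi^\pm(\theta-y)=0$. Given $N\ge1$, we consider the operators
\begin{align}\label{digit}
L=L_0+\Theta\sum_{i=1}^N\sum_{y\in\mathcal Y}\kappa_{i,y}\,q^{i\s}\delta^2_{q^{-i}y},\qquad L_0=\sum_{k\in\Z}q^{k\s}\delta^2_{q^{-k}},
\end{align}
with $\kappa_{i,y}\in[0,1]$ and a constant $\Theta$ to be fixed. They belong to $\cG^\s(\lambda,\Lambda,0)$, with $\lambda,\Lambda$ depending only on $\s,q,\Theta$. No constant below depends on $N$.

\medskip
\textbf{Step 2:} Two Lyapunov functions.

For each sign define $W_0^\pm=1$ and
\[
g^\pm=q^{6\phi^\pm},\qquad W_j^\pm(x)=\prod_{i=1}^jg^\pm(q^ix),\qquad V^\pm=\sum_{j=1}^N(8q^\s)^{-j}W_j^\pm.
\]
Since $W_N^+W_N^-=q^{6N}$, we have $\max(V^+,V^-)\ge(q/8)^N\ge2^N$. We claim that for each sign and each $x$, some operator \eqref{digit} satisfies $LV^\pm(x)\le C$.

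We drop the sign. The first two derivatives of $\log W_j$ are bounded by $C_0q^j\log q$ and $C_0q^{2j}\log q$, where $C_0$ denotes constants independent of $q$. So for large $q$ and $|y|\le2q^{-j-1}$,
\begin{align}\label{slow}
W_j(x+y)\le2W_j(x),\qquad|\delta^2_yW_j|\le C_0(\log q)^2q^{2j}y^2\,W_j.
\end{align}
A jump of length $q^{-k}$ does not change the factors with $i\ge k$. Hence $\delta^2_{q^{-k}}W_j\le2W_j$ for $k\le j$. Using \eqref{slow} for $k>j$, we get $L_0W_j\le C_1q^{j\s}W_j$ with $C_1=C_1(q,\s)$.

Let $I=\{1\le i\le N:g(q^ix)\ge4\}$. If $i$ is the largest element of $I\cup\{0\}$ not exceeding $j$, then $W_j(x)\le4^{j-i}W_i(x)$. Therefore, at $x$,
\begin{align}\label{loss}
L_0V\le C_1\sum_{j=1}^N8^{-j}W_j\le2C_1\Big(1+\sum_{i\in I}8^{-i}W_i\Big).
\end{align}

For $i\in I$ choose $y\in\mathcal Y$ with $g(q^ix+y)=g(q^ix-y)=1$, and let $y_i=q^{-i}y$. The jumps $\pm y_i$ divide the $i$-th factor by at least $4$. They fix the later factors, and they at most double $W_{i-1}$. So $\delta^2_{y_i}W_j\le-W_j$ at $x$ for $j\ge i$. For $j<i$ we use \eqref{slow} and $W_j\le W_i$. Since $\s<2$, for large $q$ this gives
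\[
q^{i\s}\delta^2_{y_i}V\le8^{-i}W_i\Big(-1+C_0(\log q)^2\sum_{l\ge1}(8q^{\s-2})^l\Big)\le-\tfrac12\,8^{-i}W_i.
\]
In view of \eqref{loss}, the claim holds with $\Theta=4C_1$.

\medskip
\textbf{Step 3:} The solution.

Let $\Phi$ be smooth, convex and non-increasing, with $\Phi(0)=1$ and $\Phi=0$ on $[1,\infty)$. Put $z^\pm=\Phi(2^{-N}V^\pm)$. At each $x$ one of $z^\pm$ vanishes, and hence has a minimum there. To the other we apply Step 2 and the convexity of $\Phi$. So some operator \eqref{digit} satisfies $Lz^\pm(x)\ge-C2^{-N}$ for both signs. By continuity and a partition of unity, there are smooth periodic coefficients $\kappa_{i,y}(x)$ for which this holds at all points, with a larger $C$. Call the resulting operator $L$.

The operator $L-L_0$ is bounded on every periodic Sobolev space $H^s$, and $1-L_0:H^{s+\s}\to H^s$ is an isomorphism. By the Fredholm alternative and the maximum principle, the equation
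\[
u-Lu=z^+-z^-
\]
has a smooth periodic solution, with $|u|\le1$ and $|Lu|\le2$. Since $z^++z^-\le1$, comparison gives
\[
2z^+-1-C2^{-N}\le u\le1-2z^-+C2^{-N}.
\]

Fix $k\ge1$ with $q^{-k}<\e$. Each $\phi^\pm$ vanishes on an interval of length $2\e_0>2/q$. By nested intervals there are $x^\pm\in[0,q^{-k}]$ with $g^\pm(q^ix^\pm)=1$ for all $i\ge k$. Then $V^\pm(x^\pm)\le q^{6k}$, so $z^\pm(x^\pm)\to1$ as $N\to\infty$. Hence $u(x^+)-u(x^-)\ge1$ for large $N$.

It remains to remove the bounded right side. Add to $u$ a fixed smooth function, bounded by $3$, that equals $0$ for $|x|\le2$, $3$ for $4\le|x|\le6$, and $-3$ for $9\le|x|\le11$. In $(-1,1)$ the new function satisfies $|Lu|\le C$, $\delta_5^2u\ge2$ and $\delta_{10}^2u\le-2$. So adding to $L$ suitable bounded non-negative multiples of $\delta_5^2$ and $\delta_{10}^2$, depending on $x$, yields $L_xu(x)=0$ there.
\end{proof}

\end{document}
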